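\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{dfn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\GC}{\mathsf{P}}
\newcommand{\Can}{\mathsf{Q}}
\newcommand{\D}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{Log-Sobolev Transference Across a Conservation Law\\ with Applications to Kawasaki Dynamics\\ in the Entire One-Phase Region}
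\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that log-Sobolev inequalities pass from the grand canonical ensemble to the canonical one. If a measure on $\R^n$ has curvature bounded below, and its exponential tilts in one direction satisfy a uniform log-Sobolev inequality, then so do all of its sections orthogonal to that direction. The estimate is dimension-free and requires no smallness, locality or product structure. Our main application is to the Kawasaki dynamics of the Ising model on a torus of side $L$, in any dimension $d\ge2$ and at any temperature. Its log-Sobolev constant is of order $L^{-2}$ if and only if the temperature is above the critical one or the magnetization lies outside the closed coexistence interval. We also obtain the diffusive bound for the conservative lattice $\varphi^4$ model up to the critical point, and we solve Varadhan's characterization problem for all single-site potentials whose second derivative is bounded below.
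\end{abstract}

\section{Introduction}

The equivalence of ensembles says that fixing the mean spin of a large system has the same thermodynamic effect as applying a suitable external field. Relaxation to equilibrium is a finer matter. It is governed by functional inequalities, which are sensitive to sets of very small measure, and for conservative systems these have mostly been proved by induction on sub-systems. A sub-system may have any density, so the induction needs good behavior at every density and breaks down once the model has a phase transition. In this work we deduce the canonical inequality directly from the grand canonical one.

For a probability measure $\nu$ and $F\ge0$, write $\Ent_\nu(F)=\int F\log F\,d\nu-\int F\,d\nu\,\log\int F\,d\nu$.

\begin{dfn*}
A probability measure $\nu$ on a Euclidean space satisfies $\LS(A,B)$ if
\[
\Ent_\nu(f^2)\le A\int|\nabla f|^2d\nu+B\int f^2d\nu\qquad\forall f\in C_c^\infty .
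\]
We call $B$ the defect and write $\LS(A)=\LS(A,0)$. The log-Sobolev constant $\rho_{LS}(\nu)$ is the largest $\rho$ for which $\LS(2/\rho)$ holds. The spectral gap $\rho_{SG}(\nu)\ge\rho_{LS}(\nu)$ is the largest $\rho$ with $\rho\,\Var_\nu(f)\le\int|\nabla f|^2d\nu$ for all $f$.
\end{dfn*}

\subsection{The Transference Principle -- A First Statement}

Let $\mu=e^{-H(x)}dx$ be a probability measure on $\R^n$, $n\ge2$, and let $\theta$ be a unit vector. The grand canonical measures are the normalized tilts $\mu^a\propto e^{a\ip{x,\theta}}\mu$. The canonical measures are $\mu_E\propto e^{-H}d\mathrm{vol}_E$, where $E$ is an affine hyperplane orthogonal to $\theta$.

\begin{thm}[Transference Across a Conservation Law]\label{thm:main}
Let $H\in C^2(\R^n)$ satisfy $\Hess H\ge-\kappa\,\mathrm{Id}$, with $\kappa\ge0$. Assume that for every $a\in\R$ the measure $\mu^a$ is well defined and $\rho_{LS}(\mu^a)\ge\rho>0$. Then for every affine hyperplane $E$ orthogonal to $\theta$, the measure $\mu_E$ is well defined and
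\[
\rho_{LS}(\mu_E)\ge c\,\rho\,\exp(-C\kappa/\rho),
\]
where $c,C>0$ are universal constants.
\end{thm}

The theorem may be iterated to handle any fixed number of linear conservation laws. Its idea is visible in a deterministic analogue. Suppose that each $H_a=H-a\ip{\cdot,\theta}$ satisfies $H_a-\inf H_a\le A|\nabla H_a|^2$. At a point $x\in E$, the choice $a=\partial_\theta H(x)$ cancels the normal derivative, and so $H|_E$ satisfies the same inequality. For measures, we make such a choice after Gaussian smoothing, by means of a partition of unity indexed by $a$. This produces a dimension-free defect, which is removed by the next result.

\begin{thm}[Removing the Defect]\label{thm:tight}
Let $\nu=e^{-U}dx$ be a probability measure on $\R^n$, with $U$ smooth and $\Hess U\ge-\kappa\,\mathrm{Id}$, $\kappa\ge0$. If $\nu$ satisfies $\LS(A,B)$, then
\[
\rho_{SG}(\nu)\ge A^{-1}\exp(-4B-2\kappa A-9).
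\]
Consequently $\nu$ satisfies $\LS(Ae^{C(1+B+\kappa A)})$, with $C$ universal.
\end{thm}

\subsection{The Conservative Ising Model}

Let $d\ge2$, $\beta\ge0$ and $n=L^d$. The Ising measure on the torus $(\mathbb Z/L\mathbb Z)^d$ is
\[
\GC_h(\sigma)\propto\exp\Big(\beta\sum_{i\sim j}\sigma_i\sigma_j+h\sum_i\sigma_i\Big),\qquad\sigma\in\{\pm1\}^n,
\]
where the first sum runs over edges. Let $\Can_s$ be its conditioning on $\bar\sigma:=\frac1n\sum_i\sigma_i=s$. Write $\nabla_{ij}f(\sigma)=f(\sigma^{ij})-f(\sigma)$, where $\sigma^{ij}$ has the spins at $i$ and $j$ exchanged. The constants $\rho^{\rm Kaw}_{LS}(L,s)$ and $\rho^{\rm Kaw}_{SG}(L,s)$ of the Kawasaki dynamics are defined as above, with the Dirichlet form $\sum_{i\sim j}\int(\nabla_{ij}f)^2d\Can_s$.

Denote by $\beta_c$ the critical inverse temperature and by $m_*=m_*(\beta)$ the spontaneous magnetization. The \emph{one-phase region} is
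\[
\U_\beta=(-1,1)\ \text{ if }\beta<\beta_c,\qquad\U_\beta=\{m:\ m_*<|m|<1\}\ \text{ if }\beta\ge\beta_c .
\]

\begin{thm}\label{thm:ising}
Let $s_L$ be attainable values of $\bar\sigma$ with $s_L\to m\in(-1,1)$.
\begin{enumerate}
\item If $m\in\U_\beta$, there are $c,C>0$ depending only on $d,\beta,m$ such that for all large $L$,
\begin{equation}\label{eq:exchange}
\Ent_{\Can_{s_L}}(f^2)\le\frac Cn\sum_{i,j}\int(\nabla_{ij}f)^2d\Can_{s_L}\qquad\forall f,
\end{equation}
and
\[
cL^{-2}\le\rho^{\rm Kaw}_{LS}(L,s_L)\le\rho^{\rm Kaw}_{SG}(L,s_L)\le CL^{-2}.
\]
\item If $m\notin\U_\beta$, then $L^2\rho^{\rm Kaw}_{LS}(L,s_L)\to0$.
\end{enumerate}
\end{thm}

In particular, the continuous-time dynamics mixes in time $O(L^2\log L)$ throughout the one-phase region. When $\beta\ge\beta_c$, there is no uniform log-Sobolev inequality at $h=0$. We therefore prove a local form of the transference principle, Proposition \ref{prop:trans}, which requires one only for fields close to the field corresponding to $m$.

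\subsection{Continuous Spin Models}

Let $E_s=\{x\in\R^n:\frac1n\sum x_i=s\}$, and let $\mu_{n,s}$ be the canonical measure on $E_s$ for the Hamiltonian $\sum_iV(x_i)$. Varadhan \cite{Var} asked which potentials $V$ have a spectral gap bounded below uniformly in $n$ and $s$. Each of the first three conditions below includes the requirement that the measures be well defined.

\begin{thm}\label{thm:varadhan}
Let $V\in C^2(\R)$ with $\inf V''>-\infty$. The following are equivalent:
\begin{enumerate}
\item $\inf_s\rho_{SG}(\mu_{2,s})>0$.
\item $\inf_{n\ge2}\inf_s\rho_{SG}(\mu_{n,s})>0$.
\item $\inf_{n\ge2}\inf_s\rho_{LS}(\mu_{n,s})>0$.
\item $V=V_0+V_1$, where $V_0-\alpha x^2/2$ is convex for some $\alpha>0$, and $\omega:=\sup V_1-\inf V_1<\infty$.
\end{enumerate}
In that case (3) remains true when $\ip{b,x}-\ip{Ax,x}$ is added to the Hamiltonian, uniformly over $b\in\R^n$ and symmetric matrices $A$ with $\|A\|_{op}\le\alpha e^{-\omega}/12$.
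\end{thm}

Strong interactions are also allowed. The $\varphi^4$ measure $\mu$ on $(\mathbb Z/L\mathbb Z)^d$ has the Hamiltonian
\[
\frac12\sum_{i\sim j}(x_i-x_j)^2+\sum_i\Big(\frac g4x_i^4+\frac r2x_i^2\Big),\qquad g>0,\ r\in\R .
\]
Its critical point $r_c(g)$ is the infimum of those $r$ for which the susceptibility $\sum_j\int x_0x_j\,d\mu$ is bounded in $L$.

\begin{thm}\label{thm:phi4}
If the susceptibility is at most $\chi$, then $\rho_{LS}(\mu_{E_s})\ge c(r,\chi)>0$ for all $s\in\R$. Hence for every $r>r_c(g)$, the conservative dynamics with Dirichlet form $\sum_{i\sim j}\int(\partial_if-\partial_jf)^2d\mu_{E_s}$ has log-Sobolev constant at least $cL^{-2}$, uniformly in $s$ and $L$.
\end{thm}

\subsection{Comparison with Earlier Results}

The idea of treating a canonical ensemble by thickening it and transferring an inequality onto it is due to Barthe and Milman \cite{BM}. Their log-Sobolev transference passes through concentration, and so, like the criteria of Wang \cite{Wang} and Milman \cite{Mil}, it needs $\kappa$ to be small compared with $\rho$. Theorem \ref{thm:tight} is what frees us from this condition. A qualitative spectral gap for ergodic hyperbounded semigroups was obtained by Miclo \cite{Miclo}; the point here is the dimension-free estimate. The question on convex potentials left open in \cite{BM} is a case of the KLS conjecture, which has now been proved (see \cite{BKL}). We do not use that result.

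For lattice gases, the scale $L^{-2}$ was established by Lu and Yau \cite{LY}, Yau \cite{Yau}, and Cancrini, Martinelli and Roberto \cite{CM,CMR}. These works allow general boundary conditions, whereas we treat only the torus. On the other hand, they assume strong mixing uniformly in the chemical potential, which fails for every $\beta\ge\beta_c$. Bauerschmidt, Bodineau and Dagallier \cite{BBD} obtained the log-Sobolev bound up to a logarithm, under a covariance condition for all external fields. They asked whether the logarithm can be removed, and whether their condition holds up to $\beta_c$. Theorem \ref{thm:ising} gives the sharp bound without checking that condition. At low temperature, Kuchukova, Pappik, Perkins and Yap \cite{KPPY} proved rapid mixing of long-range exchanges on bounded-degree graphs above a degree-dependent magnetization threshold. Cancrini, Cesi and Martinelli \cite{CCM} proved slow relaxation in the planar coexistence region. We know of no earlier diffusive bound which reaches the coexistence curve.

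For continuous spins, sufficient conditions in Varadhan's problem were found by Caputo \cite{Cap} and by Menz and Otto \cite{MO}. The latter prove (3) from (4) when $V_1'$ is also bounded, with no lower bound on $V''$. Theorem \ref{thm:varadhan} supplies a necessary and sufficient condition in the semi-convex class. Weak interactions were treated by Menz \cite{Menz} for perturbed quadratic potentials. They were also treated in \cite{BM}, under a two-sided bound on $V''$ with small negative part, and with constants depending on $\|A\|_{HS}$. Kwon and Menz \cite{KM} treated strong interactions in one dimension. Theorem \ref{thm:phi4} is the conservative counterpart of a theorem of Bauerschmidt and Dagallier \cite{BD}.

Our use of Gaussian smoothing follows \cite{BB,BBD,CE}. The main new steps are the localization of the chemical potential and the removal of the resulting defect.

\medskip

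Section \ref{sec:trans} proves Theorem \ref{thm:tight} and the local transference principle. Section \ref{sec:cont} treats continuous spins, and Section \ref{sec:ising} the Ising model. The Appendix states the known facts we use and proves two auxiliary inputs.

\section{The Transference Principle}\label{sec:trans}

Throughout, $G$ is a standard Gaussian vector in $\R^n$, independent of everything else, and $\gamma$ is its law. Integration by parts and Cauchy--Schwarz give
\begin{equation}\label{eq:gauss}
\int\ip{y,\theta}^2f^2d\gamma\le4\int|\nabla f|^2d\gamma+2\int f^2d\gamma .
\end{equation}

\subsection{Removing the Defect under a Curvature Lower Bound}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
The inequality $\LS(A,B)$ extends to $H^1(\nu)$. It shows that the squares of the functions in a bounded subset of $H^1(\nu)$ are uniformly integrable. By Rellich's theorem on balls, $H^1(\nu)$ therefore embeds compactly in $L^2(\nu)$. Hence $\lambda=\rho_{SG}(\nu)$ is positive, and there is a smooth $u$ with $\int u^2d\nu=1$ and $-\mathcal Lu=\lambda u$, where $\mathcal L=\Delta-\nabla U\cdot\nabla$. We may assume that $\lambda A\le1$.

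Set $g=|\nabla u|/\sqrt\lambda$, so that $\int g^2d\nu=1$. The integrated Bochner formula gives
\[
\int\|\Hess u\|_{HS}^2d\nu\le\int(\mathcal Lu)^2d\nu+\kappa\int|\nabla u|^2d\nu=\lambda(\lambda+\kappa);
\]
this inequality extends from $C_c^\infty$ to the domain of $\mathcal L$ by essential self-adjointness. Thus $\int|\nabla g|^2d\nu\le\lambda+\kappa$, and
\begin{equation}\label{eq:entg}
\Ent_\nu(g^2)\le D:=1+\kappa A+B .
\end{equation}
We show that if $\lambda$ were too small, $g^2$ would concentrate on too small a set.

Let $\eta=e^{-B-1}$ and $\delta=\eta/2$. Call $t\in\R$ \emph{heavy} if $\nu(|u-t|<\delta)>\eta$, and \emph{light} otherwise. By Fubini's theorem, the heavy points have Lebesgue measure at most $2\delta/\eta=1$. Let $\psi(t)=\delta^{-1/2}\cos(\pi t/2\delta)1_{|t|<\delta}$, so that $\int\psi^2=1$ and $\int\psi'^2=\pi^2/\eta^2$. Define
\[
\zeta=\int_{\text{light}}\psi(u-t)^2dt\ \in[0,1].
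\]
Jensen's inequality gives $\Ent_\nu(f^2)\ge-\log\nu(f\ne0)\int f^2d\nu$. For light $t$, the hypothesis therefore yields
\[
\int\psi(u-t)^2d\nu\le A\int\psi'(u-t)^2|\nabla u|^2d\nu .
\]
Integrating over $t$, we obtain
\begin{equation}\label{eq:zeta}
\int\zeta\,d\nu\le\pi^2A\lambda/\eta^2 .
\end{equation}

Next, let $\Psi$ be the primitive of $\psi^2$ with values in $[-\frac12,\frac12]$. For every $t$, the eigenvalue equation gives
\[
\int\psi(u-t)^2g^2d\nu=\int u\,\Psi(u-t)\,d\nu\le\tfrac12 .
\]
Integrating over the heavy points shows that $\int\zeta g^2d\nu\ge\frac12$. By \eqref{eq:entg} and the entropy inequality \eqref{eq:entineq},
\[
D+1\le\int(2D+2)\zeta g^2d\nu\le D+\log\int e^{(2D+2)\zeta}d\nu\le D+e^{2D+2}\int\zeta\,d\nu .
\]
Together with \eqref{eq:zeta}, this gives $A\lambda\ge\pi^{-2}\eta^2e^{-2D-2}\ge e^{-4B-2\kappa A-9}$. The last assertion follows from Rothaus' lemma.
\end{proof}

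\subsection{Gaussian Thickening}

The following lemma recovers a measure from its Gaussian smoothing. It is a form of the two-scale and entropic stability arguments of \cite{GOVW,BB,CE}.

\begin{lem}\label{lem:unsmooth}
Let $X$ be a random vector in $\R^n$ and $Y=X+G$. Assume that $\Cov(X|Y=y)\le K\,\mathrm{Id}$ for all $y$, and that the law of $Y$ satisfies $\LS(A)$. Then for bounded $F\ge0$,
\[
\Ent(F(X))\le(1+AK/2)\;\E\,\Ent(F(X)\,|\,Y).
\]
If $K\le\frac12$, the assumption on the law of $Y$ holds automatically with $A=4$.
\end{lem}

\begin{proof}
The conditional laws $\pi_y$ are exponential tilts of one another. The covariance bound thus implies $\log\int e^{\ip{v,x-\bar x}}d\pi_y\le K|v|^2/2$, where $\bar x$ is the barycenter of $\pi_y$. Put $\bar F(y)=\int F\,d\pi_y$. The vector $\nabla\log\bar F$ is the difference between the barycenters of $F\pi_y/\bar F$ and $\pi_y$. By \eqref{eq:entineq}, its squared length is at most $2K\,\Ent_{\pi_y}(F)/\bar F$. Hence $|\nabla\sqrt{\bar F}|^2\le\frac K2\Ent_{\pi_y}(F)$, and the claim follows from
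\[
\Ent(F(X))=\E\,\Ent(F(X)|Y)+\Ent(\bar F(Y)).
\]
Finally, the potential of $Y$ has Hessian $\mathrm{Id}-\Cov(\pi_y)$, so the Bakry--\'Emery criterion applies when $K\le\frac12$.
\end{proof}

We now set up a framework which covers both continuous and discrete spins. Let $E=\theta^\perp$ and $\partial=\partial_\theta$. Let $\mu$ be a probability measure on $\R^n$ all of whose tilts $\mu^a$ exist, let $\mu_E$ be a probability measure on $E$, and let $Z_E>0$. Set
\[
\Lambda(y)=\log\int e^{\ip{x,y}-|x|^2/2}d\mu,\qquad\Lambda_E(y)=\log\Big(Z_E\int e^{\ip{x,y}-|x|^2/2}d\mu_E\Big),\qquad p=e^{\Lambda_E-\Lambda}.
\]
The functions $\Lambda,\Lambda_E$ are smooth and convex on $\R^n$, and $\partial\Lambda_E=0$. The thickened measures
\[
\nu^a=\mu^a*\gamma,\qquad\nu=\mu_E*\gamma
\]
have densities proportional to $e^{\Lambda(y+a\theta)}$ and $e^{\Lambda_E(y)}$ with respect to $\gamma$. Consequently
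\begin{equation}\label{eq:density}
\frac{d\nu}{d\nu^a}(y)=\frac{p(y+a\theta)}{P_a},\qquad P_a=\int p(y+a\theta)\,d\nu^a(y).
\end{equation}

\begin{dfn*}
We say that the \emph{$K$-regularity assumptions} hold, where $K\ge1$, if $\Hess\Lambda\le K\,\mathrm{Id}$, $\Hess\Lambda_E\le K\,\mathrm{Id}$, and there is a smooth $w:\R^n\to(0,K]$ such that:
\begin{enumerate}
\item[(R1)] $|\nabla\log w|\le K$ and $|\partial\log w|\le Kw$.
\item[(R2)] $0<\partial^2\Lambda\le Kw^2$ and $w\,|\nabla\partial\Lambda|\le K\partial^2\Lambda$.
\item[(R3)] $pw\le K$ everywhere. Every line parallel to $\theta$ contains a zero of $\partial\Lambda$, and $pw\ge1/K$ at that zero.
\end{enumerate}
\end{dfn*}

In the applications, $p$ is the density at $0$ of a one-dimensional log-concave law, and $w$ is the width of that law. No uniform lower bound on $w$ is assumed. For the rest of this section, $c,C>0$ depend only on $K$.

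\subsection{Localizing the Chemical Potential}

\begin{lem}\label{lem:partition}
Under the $K$-regularity assumptions, there are functions $\chi_a(y)$, smooth in $(a,y)\in\R\times\R^n$, such that for every $y$,
\begin{equation}\label{eq:partition}
\int\chi_a(y)^2da=1,\qquad\int|\nabla\chi_a(y)|^2da\le C,
\end{equation}
and whenever $\chi_a(y)\ne0$,
\begin{equation}\label{eq:support}
(pw)(y+a\theta)\ge c,\qquad|\nabla\log p|(y+a\theta)\le C .
\end{equation}
\end{lem}

\begin{proof}
For $z\in E$, let $b_*(z)$ be the unique zero of $b\mapsto\partial\Lambda(z+b\theta)$, and let $w_*(z)=w(z+b_*(z)\theta)$. By the implicit function theorem and (R2), $b_*$ is smooth and $w_*|\nabla b_*|\le K$. Then (R1) gives $|\nabla\log w_*|\le K+K^2$.

Fix a smooth $\phi$ supported in $[-\frac1{2K},\frac1{2K}]$ with $\int\phi^2=1$. For $y=z+r\theta$, define
\[
\chi_a(y)=\sqrt{w_*(z)}\;\phi(t),\qquad t=w_*(z)\,(a+r-b_*(z)).
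\]
The gradient $\nabla t=t\nabla\log w_*+w_*(\theta-\nabla b_*)$ is bounded when $|t|\le1$. Hence $|\nabla\chi_a|^2\le Cw_*(\phi^2+\phi'^2)(t)$. Since $dt=w_*\,da$, this proves \eqref{eq:partition}.

If $\chi_a(y)\ne0$, then $y'=y+a\theta$ lies on the segment $\{z+b\theta:|b-b_*|\le1/(2Kw_*)\}$. By (R1), $|\partial(1/w)|\le K$, so $\frac23w_*\le w\le2w_*$ on this segment. By (R2), $\Lambda$ varies by at most $1/(2K)$ there, while $\Lambda_E$ is constant. The first bound in \eqref{eq:support} now follows from (R3).

For the second, note that $\Hess\log p\ge-K\,\mathrm{Id}$. For every unit vector $v$, (R3) and (R1) give
\[
\log p(y')+\ip{\nabla\log p(y'),v}-\frac K2\le\log p(y'+v)\le\log K-\log w(y')+K .
\]
As $(pw)(y')\ge c$, the gradient is bounded.
\end{proof}

\subsection{Log-Sobolev Transference from $\nu^a$ to $\nu$}

Condition (b) below says that the tilts outside $J$ cannot bring mass near $E$ at low energy cost.

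\begin{prop}[Local Transference]\label{prop:trans}
Let the $K$-regularity assumptions hold. Let $M\ge1$, $N\ge0$ and $J\subset\R$, and assume that:
\begin{enumerate}
\item[(a)] For $a\in J$, the measure $\nu^a$ satisfies $\LS(M)$.
\item[(b)] For $a\notin J$ and $g\in C_c^\infty$,
\[
N\int g^2d\nu^a\le M\int\big(|\nabla g|^2+(1+\ip{y,\theta}^2)g^2\big)d\nu^a .
\]
\item[(c)] Either $J=\R$, or $\nu$ satisfies $\LS(M,N)$.
\end{enumerate}
Then $\nu$ satisfies $\LS(e^{CM})$. In particular, the constant does not depend on $N$ or $n$.
\end{prop}

\begin{proof}
Let $f\in C_c^\infty$, and set $f_a=f\chi_a$ and $g_a=f_a\sqrt{d\nu/d\nu^a}$. Then $g_a^2\nu^a=f_a^2\nu$, and by \eqref{eq:density} and \eqref{eq:support},
\begin{equation}\label{eq:energy}
\int|\nabla g_a|^2d\nu^a\le C\int(|\nabla f_a|^2+f_a^2)\,d\nu .
\end{equation}
We claim that for every $a$,
\begin{equation}\label{eq:piece}
\Ent_\nu(f_a^2)\le CM\int\big(|\nabla f_a|^2+(1+\ip{y,\theta}^2)f_a^2\big)d\nu .
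\end{equation}
If $a\notin J$, apply (c) to $f_a$. Its defect term equals $N\int g_a^2d\nu^a$, which is bounded by (b) and \eqref{eq:energy}.

If $a\in J$, we may assume by homogeneity that $\int f_a^2d\nu=1$. Let $\ell(y)=-\log w(y+a\theta)$, a $K$-Lipschitz function. We have $p(\cdot+a\theta)\le Ke^\ell$ everywhere, and $p(\cdot+a\theta)\ge ce^\ell$ where $g_a\ne0$. Therefore
\begin{align*}
\Ent_\nu(f_a^2)&=\Ent_{\nu^a}(g_a^2)+\log P_a-\int\log p(y+a\theta)\,g_a^2\,d\nu^a\\
&\le\Ent_{\nu^a}(g_a^2)+C+\log\int e^\ell d\nu^a-\int\ell\,g_a^2\,d\nu^a\\
&\le2\,\Ent_{\nu^a}(g_a^2)+C+\log\int e^\ell d\nu^a+\log\int e^{-\ell}d\nu^a,
\end{align*}
where the last step is \eqref{eq:entineq}. By the Herbst argument, the last two terms add up to at most $MK^2/2$. Now (a) and \eqref{eq:energy} give \eqref{eq:piece}.

Entropy is convex and homogeneous of degree one, so $\Ent_\nu(f^2)\le\int\Ent_\nu(f_a^2)\,da$. Integrating \eqref{eq:piece} and using \eqref{eq:partition}, we obtain
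\[
\Ent_\nu(f^2)\le CM\int\big(|\nabla f|^2+(1+\ip{y,\theta}^2)f^2\big)d\nu .
\]
The measure $\nu$ is a mixture of translates of $\gamma$ by vectors in $E$, so it also satisfies \eqref{eq:gauss}. Hence it satisfies $\LS(CM,CM)$. Its potential has Hessian $\mathrm{Id}-\Hess\Lambda_E\ge-K\,\mathrm{Id}$, and Theorem \ref{thm:tight} completes the proof.
\end{proof}

\section{Continuous Conservative Spin Models}\label{sec:cont}

\subsection{Log-Sobolev Transference from $\mu^a$ to $\mu_E$}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Translate so that $E=\theta^\perp$, and rescale so that $\max(2\kappa,\rho)=1$. Let $\pi_y\propto e^{\ip{x,y}-|x|^2/2}\mu$, and let
\[
\Lambda_E(y)=\log\int_Ee^{\ip{x,y}-|x|^2/2-H(x)}d\mathrm{vol}_E .
\]
The potential of $\pi_y$ has Hessian at least $\frac12\mathrm{Id}$. Thus $\pi_y$ and its section by $E$ satisfy $\LS(4)$, and their covariance matrices $\Hess\Lambda$ and $\Hess\Lambda_E$ are at most $2\,\mathrm{Id}$.

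Under $\pi_y$, the variable $\ip{x,\theta}$ has a log-concave density, by Pr\'ekopa's theorem. Its mean is $\partial\Lambda(y)$, and its density at $0$ is $p(y)$. Let $w^2=\partial^2\Lambda$ be its variance, and put $\xi=\ip{x,\theta}-\partial\Lambda$. By Theorem \ref{thm:1d}, $\E\xi^4\le Cw^4$. For a unit vector $v$, Cauchy--Schwarz gives
\[
|\partial_v(w^2)|=|\Cov_{\pi_y}(\xi^2,\ip{x,v})|\le Cw^2(\partial_v^2\Lambda)^{1/2},\qquad|\partial_v\partial\Lambda|\le\sqrt2\,w .
\]
These inequalities yield (R1) and (R2). Since $\mu$ has full support, $\partial\Lambda$ takes every real value on each line parallel to $\theta$. Theorem \ref{thm:1d} then gives (R3). The resulting $K$ is universal.

Each $\nu^a$ satisfies $\LS(M)$ with $M=2+2/\rho\le4+4\kappa/\rho$. By the Herbst argument,
\[
Z_E:=\int_Ee^{-H}d\mathrm{vol}_E=\int p\,d\nu^0\le K\int w^{-1}d\nu^0<\infty,
\]
so $\mu_E$ is well defined. Proposition \ref{prop:trans} with $J=\R$ shows that $\nu$ satisfies $\LS(e^{CM})$. Apply Lemma \ref{lem:unsmooth} with $X\sim\mu_E$. The conditional laws are the sections of the $\pi_y$, which satisfy $\LS(4)$. Hence $\rho_{LS}(\mu_E)\ge e^{-C'M}\ge c\rho\,e^{-C''\kappa/\rho}$.
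\end{proof}

\subsection{Varadhan's Problem}

\begin{proof}[Proof of Theorem \ref{thm:varadhan}]
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are immediate.

Assume (4). We prove (3) directly in the presence of $A$ and $b$. Let $\rho_0=\alpha e^{-\omega}$ and $T=(2A+\frac{\rho_0}3\mathrm{Id})^{1/2}$, so that $0<T^2\le\frac{\rho_0}2\mathrm{Id}$. Let $x$ have the unconditioned Gibbs law, and put $X=Tx$. Given $X+G$, the $x_i$ are independent, with potentials equal to $V+\rho_0x_i^2/6$ up to affine terms. This conditional law satisfies $\LS(2/\rho_0)$, by the Bakry--\'Emery criterion, the Holley--Stroock lemma and tensorization. In particular, Lemma \ref{lem:unsmooth} applies with $K=\frac12$. The Gibbs law therefore satisfies $\LS(4/\rho_0)$ for every $b$, and Theorem \ref{thm:main} gives (3).

Assume (1), and let $V''\ge-\kappa$ with $\kappa\ge0$. Constants below do not depend on $s$. Parametrizing $E_s\subset\R^2$ by $(s+t,s-t)$, we obtain the even density
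\[
q(t)=q(0)e^{-W_s(t)},\qquad W_s(t)=V(s+t)+V(s-t)-2V(s),
\]
whose spectral gap is at least $c$. The function $W_s+\kappa t^2$ is even and convex, so $W_s\ge-\kappa t^2$. Testing the spectral gap on $\max(-1,\min(t,1))$ gives $\int_{-1}^1q\ge c$, and hence $q(0)\ge c$. Testing it on $t$ gives $\int t^2q\le C$.

Suppose that $W_s(t)\le1$ for some $t\ge2$. By convexity, $W_s(u)\le1+\kappa u(t-u)\le1+\kappa$ for $u\in[t-1/t,t]$. This interval contributes at least $ct$ to the second moment. Consequently there is $R$ such that $W_s(t)\ge1$ for all $s$ and all $t\ge R$. For such $t$ and $j=\lfloor t/R\rfloor$,
\[
W_s(t)=\sum_{|i|<j}(j-|i|)\,W_{s+it/j}(t/j)\ge j^2\ge\alpha t^2,\qquad\alpha:=\frac1{4R^2}.
\]
Thus $U=V-\alpha x^2/2$ satisfies $2U(s)\le U(s+t)+U(s-t)+C$ for all $s,t$.

We finish with a classical argument on approximately convex functions (cf.\ \cite{NN}). On a compact interval, let $\Delta$ be the largest excess of $U$ over its chord, attained at $s$. Choose $t$ so that $s+t$ is the nearer endpoint. Then $2\Delta\le\Delta+C$. So $U$ exceeds none of its chords by more than $C$, and it lies within $C$ of its convex envelope. This is (4).
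\end{proof}

\subsection{The $\varphi^4$ Model}

\begin{proof}[Proof of Theorem \ref{thm:phi4}]
We first recall the grand canonical estimate of \cite{BD}, keeping track of the field. Let $\mu_{t,b}\propto e^{\ip{b,x}-t|x|^2/2}\mu$ for $t\ge0$ and $b\in\R^n$. The inequality of Ding, Song and Sun \cite{DSS}, in its $\varphi^4$ form \cite[Section 2]{BD}, and the FKG and Griffiths inequalities give
\[
0\le\Cov_{\mu_{t,b}}(x_i,x_j)\le\int x_ix_j\,d\mu_{t,0}\le\int x_ix_j\,d\mu .
\]
Hence $\Cov(\mu_{t,b})\le\chi\,\mathrm{Id}$. Let $\rho(t)=\inf_b\rho_{LS}(\mu_{t,b})$. Lemma \ref{lem:unsmooth}, applied to $X=x/\sqrt{2\chi}$, shows that $\rho(t)\ge\frac12\rho(t+\frac1{2\chi})$. Since $\rho(t)\ge t-|r|$, we get $\rho(0)\ge c(r,\chi)$. Now apply Theorem \ref{thm:main} with $\kappa=|r|$. The last assertion follows from the discrete Poincar\'e inequality $\sum_{i\sim j}(v_i-v_j)^2\ge cL^{-2}|v|^2$, valid when $\sum v_i=0$.
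\end{proof}

\section{The Conservative Ising Model}\label{sec:ising}

In this section $s=s_L$, the side $L$ is large, and constants depend only on $d,\beta,m$. We assume that $m\in\U_\beta$ until Subsection \ref{subsec:coex}.

\subsection{Verifying the Regularity Assumptions}

Let $\mathcal A$ be the adjacency matrix of the torus, and set
\[
T=(\beta\mathcal A+(2d\beta+1)\mathrm{Id})^{1/2},\qquad\tau=\sqrt{4d\beta+1},\qquad\theta=\one/\sqrt n,\qquad X=T(\sigma-s\one).
\]
Then $\mathrm{Id}\le T\le\tau\,\mathrm{Id}$, $T\theta=\tau\theta$, and $\ip{X,\theta}=\tau\sqrt n(\bar\sigma-s)$. Let $\mu$ and $\mu_E$ be the laws of $X$ under $\GC_0$ and $\Can_s$, and let $Z_E=\sqrt n\,\mu(E)$. The tilt $\mu^a$ is the law of $X$ under $\GC_h$, with $h=\tau a/\sqrt n$.

The factor $e^{-|X|^2/2}$ cancels the interaction. Indeed, the probability measure $\pi_y\propto e^{\ip{X,y}-|X|^2/2}\GC_0$ is the product measure
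\begin{equation}\label{eq:fields}
\pi_y(\sigma)\propto e^{\ip{\varphi,\sigma}},\qquad\varphi=Ty+s\tau^2\one .
\end{equation}

\begin{lem}\label{lem:regular}
The $K$-regularity assumptions hold with $K=K(d,\beta)$.
\end{lem}

\begin{proof}
Let $v_i=\cosh^{-2}\varphi_i$, $v=\sum v_i$ and $w=\sqrt{(1+v)/n}\le\sqrt2$. We have $\Hess\Lambda=T\,\mathrm{diag}(v_i)\,T\le\tau^2\mathrm{Id}$. Under $\pi_y(\cdot\,|\,\bar\sigma=s)$, distinct spins are non-positively correlated, by Newton's inequalities, and the rows of the covariance matrix sum to zero. That matrix thus has norm at most $2$, and $\Hess\Lambda_E\le2\tau^2\mathrm{Id}$.

Note that $(\sum v_i^2)^{1/2}\le\min(v,\sqrt v)$ and $|\partial v/\partial\varphi_i|\le2v_i$. Hence $|\nabla\log w|\le\tau$ and $|\partial\log w|\le\tau/\sqrt n\le\tau w$, which is (R1). Next, $\partial^2\Lambda=\tau^2v/n$ and
\[
w|\nabla\partial\Lambda|\le\frac{\tau^2}n\sqrt{1+v}\,\min(v,\sqrt v)\le\sqrt2\,\partial^2\Lambda,
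\]
which gives (R2). Finally, $pw=\sqrt{1+v}\;\pi_y(\bar\sigma=s)$. The derivative $\partial\Lambda$ vanishes exactly when $\bar\sigma$ has mean $s$ under $\pi_y$. This happens on every line parallel to $\theta$, since $|s|<1$. Theorem \ref{thm:1d} now gives (R3).
\end{proof}

\subsection{Log-Sobolev Transference from $\GC_h$ to $\nu$}

Let $\Var_B$ denote the conditional variance given the spins outside $B$, and let
\[
\D_h(f)=\sum_i\int\Var_{\{i\}}(f)\,d\GC_h
\]
be the Glauber Dirichlet form. For $g\in C_c^\infty(\R^n)$, put $\hat g(\sigma)=(\E\,g(X(\sigma)+G)^2)^{1/2}$.

\begin{lem}\label{lem:glauber-smooth}
For all $a\in\R$ and $h=\tau a/\sqrt n$, we have $\D_h(\hat g)\le C\int|\nabla g|^2d\nu^a$.
\end{lem}

\begin{proof}
Let $\tilde g(x)=g(T(x-s\one))$ and $\xi=T^{-1}G$, so that $g(X+G)=\tilde g(\sigma+\xi)$. Let $\sigma^u$ be $\sigma$ with its $i$-th coordinate replaced by $u$. Then
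\[
(\hat g(\sigma^1)-\hat g(\sigma^{-1}))^2\le2\int_{-1}^1\E(\partial_i\tilde g)^2(\sigma^u+\xi)\,du\le C\sum_{u=\pm1}\E(\partial_i\tilde g)^2(\sigma^u+\xi).
\]
For the second inequality, write $\xi$ in law as $G/\tau$ plus an independent Gaussian vector. For $|u|\le1$, the density of $u+G_i/\tau$ is at most $e^{\tau^2/2}$ times the sum of the densities of $\pm1+G_i/\tau$.

In $\D_h$, the squared difference above has weight at most $\min(\GC_h(\sigma^1),\GC_h(\sigma^{-1}))$. Summing over these pairs and over $i$, and using $|\nabla\tilde g|\le\tau|\nabla g|$, proves the lemma.
\end{proof}

By Theorem \ref{thm:facts}, $m=\m(h_0)$ for a field $h_0$ off the transition line. Let $\delta>0$ be given by Proposition \ref{prop:glauber}, with $\delta<|h_0|$ if $\beta\ge\beta_c$.

\begin{lem}\label{lem:far}
For all $h$ with $|h-h_0|\ge\delta$, and all $f$,
\[
n\int f^2d\GC_h\le C\,\D_h(f)+C\int\ip{X,\theta}^2f^2d\GC_h .
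\]
\end{lem}

\begin{proof}
We treat $h\ge h_0+\delta$; the other case is symmetric. Write $\m(h_0+\delta)=m+3\eps$, with $\eps>0$. Choose $\ell$ so that $\ip{\sigma_0}^-_{\ell,h_0+\delta}\ge m+2\eps$, and take $L$ so large that $s\le m+\eps$. Let $B_i$ be the cube of radius $\ell$ around $i$. By monotonicity in the field and the boundary condition, the conditional mean of $\sigma_i$ given the spins outside $B_i$ is at least $s+\eps$. If $\int f^2d\GC_h=1$, it follows that
\[
\eps-\int(\sigma_i-s)f^2d\GC_h\le\int|\Cov_{B_i}(f^2,\sigma_i)|\,d\GC_h\le3\Big(\int\Var_{B_i}(f)\,d\GC_h\Big)^{1/2}.
\]
The conditional law in $B_i$ is a bounded perturbation of a product measure, uniformly in $h$ and in the boundary condition. Hence $\sum_i\int\Var_{B_i}(f)\,d\GC_h\le C\D_h(f)$. Averaging over $i$ gives
\[
\eps\le\Big(\int(\bar\sigma-s)^2f^2d\GC_h\Big)^{1/2}+C\big(\D_h(f)/n\big)^{1/2},
\]
and squaring proves the claim.
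\end{proof}

\begin{prop}\label{prop:ising-smooth}
Let $\sigma\sim\Can_s$ and $Y=X+G$. Then $\Ent_{\Can_s}(f^2)\le C\,\E\,\Ent(f(\sigma)^2|Y)$ for all $f$.
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:trans}, with $J$ the set of $a$ for which $|h-h_0|\le\delta$. The Gaussian log-Sobolev inequality gives
\[
\Ent_{\nu^a}(g^2)\le2\int|\nabla g|^2d\nu^a+\Ent_{\GC_h}(\hat g^2).
\]
So (a) follows from Proposition \ref{prop:glauber} and Lemma \ref{lem:glauber-smooth}. The same inequality holds with $\nu,\Can_s$ in place of $\nu^a,\GC_h$. Every atom of $\Can_s$ has mass at least $e^{-Cn}$, so (c) holds with $N=Cn$. For (b), apply Lemma \ref{lem:far} to $\hat g$. Then use Lemma \ref{lem:glauber-smooth}, the bound $\ip{X,\theta}^2\le2\ip{X+G,\theta}^2+2\ip{G,\theta}^2$, and \eqref{eq:gauss}.

All three conditions hold with $M$ independent of $L$. Thus $\nu$ satisfies $\LS(C)$, and Lemma \ref{lem:unsmooth} applies.
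\end{proof}

\subsection{From the Thickened Measure to Exchanges}

Inequality \eqref{eq:exchange} follows from Proposition \ref{prop:ising-smooth} and the next estimate, which uses the martingale decomposition of Lu and Yau \cite{LY}.

\begin{prop}\label{prop:exchange}
$\displaystyle\E\,\Ent(f(\sigma)^2|Y)\le\frac Cn\sum_{i,j}\int(\nabla_{ij}f)^2d\Can_s$.
\end{prop}

\begin{proof}
Identify $\sigma$ with $S=\{i:\sigma_i=1\}$. Its size $k$ satisfies $cn\le k\le(1-c)n$. By \eqref{eq:fields}, the law $\pi$ of $S$ given $Y$ is proportional to $z^S=\prod_{i\in S}z_i$, where $z_i=e^{2\varphi_i}$ and $\varphi=T^2\sigma+TG$. Given $S$, each $\varphi_i$ is Gaussian with bounded mean and variance. Hence
\begin{equation}\label{eq:moments}
\E[(z_i/z_j)^2\,|\,S]\le C\qquad\forall i,j .
\end{equation}

\emph{Step 1: a coupling.} For a set $R$ of sites, let $\pi_{R,a}$ be the law proportional to $z^A$ on the $a$-element subsets $A$ of $R$. Let $A\sim\pi_{R,a}$ and $B\sim\pi_{R,a+1}$ be independent, and let $j$ be uniform in $B\setminus A$. The involution
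\[
(A,B,j)\mapsto(B\setminus\{j\},A\cup\{j\},j)
\]
preserves the weight $z^Az^B/|B\setminus A|$. Therefore $A\cup\{j\}\sim\pi_{R,a+1}$.

\emph{Step 2: the martingale.} Fix $z$, and reveal the spins in some fixed order. Let $R=R_i$ be the set of sites which come after $i$. Let $p_i$ be the conditional probability that $i\in S$, given the earlier spins. The chain rule writes $\Ent_\pi(f^2)$ as a sum of expected two-point entropies, one for each $i$.

Every two-point law satisfies $\Ent(u^2)\le(u(1)-u(0))^2$. Here $u(1)$ and $u(0)$ are the conditional $L^2$ norms of $f$ given $i\in S$ and given $i\notin S$. We bound their difference by the coupling of Step 1 and the triangle inequality. This gives
\begin{equation}\label{eq:mart}
\Ent_\pi(f^2)\le\sum_S\pi(S)\sum_{i\in S,\,j\notin S}1_{j\in R_i}\,\frac{\Theta_i}{p_i}\,(\nabla_{ij}f)^2(S).
\end{equation}
In this formula $A=S\cap R$, $a=|A|$, and $\Theta_i=\E\,|B\setminus A|^{-1}$ with $B\sim\pi_{R,a+1}$.

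\emph{Step 3: averaging over the fields.} Let $O=R\setminus S$, $o=|O|\ge1$ and $u=\min(o,a+1)$. Denote by $\|\cdot\|$ the $L^2$ norm over $z$, given $S$. The elementary symmetric polynomials of $q$ positive numbers $x_l$ satisfy
\begin{equation}\label{eq:sym}
\frac{(q-t)^2}{\sum_lx_l^{-1}}\le\frac{(t+1)\,e_{t+1}(x)}{e_t(x)}\le\sum_lx_l,\qquad0\le t<q.
\end{equation}
Indeed, the middle term is an average of sums of $q-t$ of the $x_l$. The upper bound and \eqref{eq:moments} give
\[
\frac1{p_i}=1+\frac{e_{a+1}(z_R)}{z_i\,e_a(z_R)}\le1+\frac1{a+1}\sum_{l\in R}\frac{z_l}{z_i},\qquad\Big\|\frac1{p_i}\Big\|\le C\,\frac{a+1+o}u .
\]

The probability $r_t$ that $|B\setminus A|=t$ is proportional to $e_t(z_O)\,e_{t-1}(z_A^{-1})$, for $1\le t\le u$. Set $W=\sum_{l\in A,\,l'\in O}z_l/z_{l'}$. For $1\le t\le u/2$, the lower bound in \eqref{eq:sym} gives
\[
\frac{r_{t+1}}{r_t}\ge\frac{(o-t)^2(a+1-t)^2}{t(t+1)W}\ge\frac{o^2(a+1)^2}{32\,t^2W}.
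\]
This is at least $2$ when $t\le t_0:=\min\big(u/2,\;o(a+1)/(8\sqrt W)\big)$. Thus $r_t\le2^{t-t_0}$ for all $t$, and $\Theta_i\le C/t_0$. Since $\|\sqrt W\|\le C\sqrt{oa}$, we obtain $\|\Theta_i\|\le C/u$. By Cauchy--Schwarz,
\begin{equation}\label{eq:rate}
\E\Big[\frac{\Theta_i}{p_i}\,\Big|\,S\Big]\le C(a+1+o)\Big(\frac1{(a+1)^2}+\frac1{o^2}\Big).
\end{equation}

\emph{Step 4: averaging over the order.} Fix $S$, $i\in S$ and $j\notin S$, and order the sites by independent uniform labels. Given the label of $i$, the other sites belong to $R$ independently with some probability $x$, and $x$ is uniform on $[0,1]$. Given also that $j\in R$, the variables $a$ and $o-1$ are independent binomials, with parameters $(k-1,x)$ and $(n-k-1,x)$. We have $\E(1+\mathrm{Bin}(q,x))^{-t}\le C(1+qx)^{-t}$ for $t=1,2$. The right side of \eqref{eq:rate} therefore has conditional mean at most $C/(1+nx)$.

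After averaging \eqref{eq:mart} over $Y$ and the order, the coefficient of $\Can_s(S)(\nabla_{ij}f)^2(S)$ is thus at most $\int_0^1\frac{Cx}{1+nx}dx\le C/n$.
\end{proof}

\subsection{The Diffusive Scale}

\begin{proof}[Proof of Theorem \ref{thm:ising}(1)]
We have proved \eqref{eq:exchange}, and Lemma \ref{lem:moving} turns it into $\rho^{\rm Kaw}_{LS}\ge cL^{-2}$.

For the upper bound, take $f=\sum\phi_i\sigma_i$ with $\phi_i=\cos(2\pi i_1/L)$. Its Dirichlet form is at most $CnL^{-2}$. By greedy coloring, split all pairs of sites into at most $Cn$ families, so that different pairs in one family are at distance at least $2$. Fix a family, and condition on the sum of the spins in each of its pairs and on all other spins. The pairs are then independent, and so
\[
\Var_{\Can_s}(f)\ge c\sum_{\{i,j\}\text{ in the family}}(\phi_i-\phi_j)^2\,\Can_s(\sigma_i\ne\sigma_j).
\]
The empirical variance of $\phi$ is $\frac12$, so $\sum_{i\in S,j\notin S}(\phi_i-\phi_j)^2\ge k(n-k)/2$ for every set $S$ of size $k$. Summing over the families gives $\Var_{\Can_s}(f)\ge cn$. Hence $\rho^{\rm Kaw}_{SG}\le CL^{-2}$.
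\end{proof}

\subsection{The Coexistence Region}\label{subsec:coex}

\begin{proof}[Proof of Theorem \ref{thm:ising}(2)]
Now $\beta\ge\beta_c$, and by symmetry we may take $0\le m\le m_*$. Suppose that $\rho^{\rm Kaw}_{LS}\ge c_0L^{-2}$ along a subsequence, and allow constants to depend on $c_0$.

For a smooth $\phi$ on the unit torus, let $F=\sum_i\phi(i/L)(\sigma_i-s)$. It has mean zero under $\Can_s$. An exchange changes $\Can_s(\sigma)$ by a bounded factor, so the Dirichlet form of $e^{\lambda F/2}$ is at most
\[
C\lambda^2\sum_{i\sim j}(\phi(i/L)-\phi(j/L))^2\int e^{\lambda F}d\Can_s .
\]
The Herbst argument gives, along the subsequence,
\[
\limsup\frac1n\log\int e^Fd\Can_s\le C\int|\nabla\phi|^2 .
\]

Let $u$ be a function on the unit torus with values in $(-1,1)$, constant on the cubes of a grid, with $\int u=m$. Restrict the last expectation to configurations with prescribed magnetizations in the corresponding boxes, converging to $u$ and having the correct total. Removing the bonds between boxes changes the energy by $o(n)$. In terms of the free energy $\F$ of Theorem \ref{thm:facts}, we get
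\[
\liminf\frac1n\log\int e^Fd\Can_s\ge\int\phi\,(u-m)-\int(\F(u)-\F(m)).
\]
Optimizing over multiples of $\phi$ yields
\begin{equation}\label{eq:macro}
\Big(\int\phi\,(u-m)\Big)^2\le C\int|\nabla\phi|^2\int(\F(u)-\F(m)).
\end{equation}

If $m_*=0$, then $\beta=\beta_c$, $m=0$, and $\F(t)-\F(0)\le Ct^4$ for small $t$. Take $u=\pm\eps$ on the two halves of the torus, and $\phi=\sin(2\pi x_1)$. Then \eqref{eq:macro} reads $\eps^2\le C\eps^4$, which is false for small $\eps$.

If $m_*>0$, let $u=-m_*$ on a cube of volume $\eps$, and $u=m+(m+m_*)\eps/(1-\eps)$ elsewhere. The function $\F$ is constant on $[-m_*,m_*]$, and $\F(m_*+t)-\F(m_*)\le Ct^2$ for small $t\ge0$. The last factor in \eqref{eq:macro} is thus at most $C\eps^2$. Points have zero capacity when $d\ge2$. We may therefore choose $0\le\phi\le1$, equal to $1$ on the cube and supported in half of the torus, with $\int|\nabla\phi|^2\to0$ as $\eps\to0$. The left side of \eqref{eq:macro} is at least $c\eps^2$, which is again a contradiction.
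\end{proof}

\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{thm}{0}\setcounter{equation}{0}\setcounter{subsection}{0}

\subsection{Standard facts about entropy and one-dimensional laws}

We use the following facts; see \cite{BGL}.
\begin{itemize}
\item If $U-\alpha|x|^2/2$ is convex, then $e^{-U}dx$ satisfies $\LS(2/\alpha)$ (Bakry--\'Emery).
\item Adding a potential of oscillation $\omega$ turns $\LS(A)$ into $\LS(Ae^\omega)$ (Holley--Stroock).
\item Under products the constants $A$ combine by a maximum, and under convolution by a sum.
\item $\LS(A)$ implies $\log\int e^\ell d\nu\le\int\ell\,d\nu+A\|\ell\|_{\rm Lip}^2/4$ (Herbst).
\item $\LS(A,B)$ implies $\LS(A+(B+2)/\rho_{SG})$ (Rothaus).
\item For a probability density $F$ with respect to $\nu$,
\begin{equation}\label{eq:entineq}
\int\ell F\,d\nu\le\Ent_\nu(F)+\log\int e^\ell d\nu .
\end{equation}
\end{itemize}
We also use Shearer's inequality in the following form. Let $Z\ge0$ be a function of independent variables $(U_i)$. Let $I$ be an independent random set of indices, with $\P(i\in I)\le\eps$ for all $i$. Then $\E_I\,\Ent(\E[Z|U_I])\le\eps\,\Ent(Z)$.

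\begin{thm}\label{thm:1d}
The following hold with universal constants.
\begin{enumerate}
\item A log-concave density on $\R$ with variance $w^2$ is at most $C/w$ everywhere and at least $c/w$ at its mean. Its centered fourth moment is at most $Cw^4$.
\item The largest atom of a sum of independent Bernoulli variables with variance $v$ has mass between $c(1+v)^{-1/2}$ and $C(1+v)^{-1/2}$. If the mean is an integer, the largest atom is at the mean.
\end{enumerate}
\end{thm}

For the first part, see the Appendix of \cite{BM}. In the second, the two bounds follow from Chebyshev's inequality and Fourier inversion, and the last assertion is Darroch's theorem \cite{Dar}.

\subsection{Equilibrium facts about the Ising model}

Let $\ip{\sigma_0}^\pm_{\ell,h}$ be the mean of the central spin in $\{-\ell,\ldots,\ell\}^d$ with $\pm$ boundary condition. We say that $h$ is \emph{off the transition line} if $h\ne0$ or $\beta<\beta_c$.

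\begin{thm}\label{thm:facts}
\begin{enumerate}
\item Off the transition line, there are $c,C>0$ depending on $d,\beta,h$ such that
\begin{equation}\label{eq:WM}
\ip{\sigma_0}^+_{\ell,h}-\ip{\sigma_0}^-_{\ell,h}\le Ce^{-c\ell}.
\end{equation}
The common limit $\m(h)$ is odd and strictly increasing, and its range is $\U_\beta$.
\item For $0<h\le1$ we have $\m(h)\ge m_*+ch$. If $\beta=\beta_c$, we also have $\m(h)\ge ch^{1/3}$.
\item Consider boxes $B$ whose sides tend to infinity, with magnetizations tending to $t\in(-1,1)$. Their canonical partition functions satisfy $-|B|^{-1}\log Z_B\to\F(t)$. The function $\F$ is convex and even, it is constant on $[-m_*,m_*]$, and $\F'=\m^{-1}$ on $\U_\beta$.
\end{enumerate}
\end{thm}

The weak mixing estimate \eqref{eq:WM} is due to Ott \cite{Ott} in this generality; for $h=0$ it rests on the sharpness of the transition \cite{ABF}. The critical bound in (2) is from \cite{ABF}. The linear bound holds because $\Var_{\GC_h}(\sum\sigma_i)\ge cn$ for $|h|\le1$. For the remaining statements, see \cite[Chapters 3 and 4]{FV}.

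\subsection{Glauber dynamics on the torus}

We need the following grand canonical input in a form which is stable under small changes of the field, and we include a proof for completeness. Step 1 is the recursion of Martinelli and Olivieri \cite{MaOl}. Step 2 uses the update support of Lubetzky and Sly \cite{LS}.

\begin{prop}\label{prop:glauber}
Let $h_0$ be off the transition line. There are $\delta,C>0$ such that $\Ent_{\GC_h}(f^2)\le C\,\D_h(f)$ for all $f$, all $|h-h_0|\le\delta$ and all large $L$.
\end{prop}

\begin{proof}
Color the torus properly with $q=2d+1$ colors. Let $E_j$ resample the spins of color $j$, and let $\Pi=E_1\cdots E_qE_q\cdots E_1$, a reversible kernel. Realize each single-site update as a monotone function of the neighboring spins and a fresh uniform variable. This represents $\Pi^t$ by a monotone random map $\Phi_t$ of range $2qt$. Put
\[
\eps(t)=\max_i\P\big(\Phi_t(+)_i\ne\Phi_t(-)_i\big).
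\]

\emph{Step 1: coalescence.} Take $h=h_0$. Let $\eta=(1+\sigma_i)/2$, and let $B$ be the cube of radius $\ell$ around $i$. Let $\Pi_\pm$ be the same kernel with the spins outside $B$ frozen to $\pm$. The probability of disagreement at $i$ at time $2t$ equals
\[
\E\big[\Pi^t\eta(\Phi_t(+))-\Pi^t\eta(\Phi_t(-))\big].
\]
The integrand is always at most $\eps(t)$. Outside an event of probability at most $|B|\eps(t)$, both $\Phi_t(\pm)$ agree on $B$ with $\Phi_t(\sigma)$, where $\sigma\sim\GC_h$ is independent. In that case the integrand is at most $(\Pi_+^t\eta-\Pi_-^t\eta)(\Phi_t(\sigma))$, which is always non-negative.

The marginal of $\GC_h$ on $B$ lies stochastically between the invariant laws of $\Pi_-$ and $\Pi_+$, and $\Pi_\pm^t\eta$ are increasing. So \eqref{eq:WM} gives
\[
\eps(2t)\le(2\ell+1)^d\eps(t)^2+Ce^{-c\ell}.
\]
Comparison with $\Pi_\pm$, which satisfy Doeblin's condition, also gives $\eps(t)\le Ce^{-c\ell}+2(1-c_\ell)^t$ for some $c_\ell>0$.

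The function $\bar\eps(t)=\limsup_L\eps(t)$ satisfies both bounds for every $\ell$. Hence $\bar\eps(t)\to0$. Taking $\ell$ of order $\log(1/\bar\eps(t))$ shows that $\bar\eps(2t)\le\bar\eps(t)^{3/2}$ for large $t$. It follows that $\liminf t^d\bar\eps(t)=0$. For fixed $t$, the quantity $\eps(t)$ involves boundedly many updates, and so is Lipschitz in $h$ uniformly in $L$. We may therefore fix $t$ and $\delta$ so that, for $|h-h_0|\le\delta$ and large $L$,
\begin{equation}\label{eq:sparse}
(12qt+1)^d\eps(t)\le\tfrac13 .
\end{equation}

\emph{Step 2: entropy contraction.} Let $F\ge0$ and $a_j=\Ent(\Pi^{jt}F)$. Let $S$ be the $2qt$-neighborhood of the set where $\Phi_t(+)$ and $\Phi_t(-)$ differ. The map $\Phi_t$ depends only on the input spins in $S$. Reversibility, joint convexity of relative entropy and data processing give
\[
a_1\le\E_S\,\Ent(\E[F|\sigma_S]).
\]
Now write $\sigma=\Phi'_{2t}(\sigma^0)$, with $\sigma^0\sim\GC_h$ and an independent map $\Phi'_{2t}$ driven by uniform variables $U$. Then $\sigma_S$ is a function of $\sigma^0$ and $U_I$, where $I$ is the set of updates within distance $4qt$ of $S$. By \eqref{eq:sparse}, each update belongs to $I$ with probability at most $\frac13$. The chain rule and Shearer's inequality, applied conditionally on $\sigma^0$, give
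\[
a_1\le\E_S\,\Ent\big(\E[F(\sigma)|\sigma^0,U_I]\big)\le a_2+\tfrac13(a_0-a_2).
\]
Equivalently, $a_1-a_2\le\frac12(a_0-a_1)$. Apply this to each $\Pi^{jt}F$ and sum. Since $a_j\to0$ on a fixed torus, we get $a_0\le2(a_0-a_1)$.

\emph{Step 3: comparison with the Dirichlet form.} As $h$ is bounded, $\D_h(f)$ is comparable to $\sum_i\int(\nabla_if)^2d\GC_h$, where $\nabla_i$ is the spin-flip difference. Tensorization gives
\[
\Ent(f^2)-\Ent(E_jf^2)\le C\D_h(f).
\]
We claim also that $\D_h(\sqrt{E_jf^2})\le C\D_h(f)$. Let $i$ be a site of color other than $j$, and let $N$ consist of $i$ and its neighbors of color $j$. Let $g^2$ be obtained from $f^2$ by averaging out the other sites of color $j$. The law of those sites does not depend on the spins in $N$, so $\int(\nabla_lg)^2\le\int(\nabla_lf)^2$ for $l\in N$. Moreover, $|\nabla_i\sqrt{E_jf^2}|$ is at most the oscillation of $g$ over the spins in $N$. Its squared norm is therefore at most $C\sum_{l\in N}\int(\nabla_lf)^2$, which proves the claim.

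Telescoping over the $2qt$ factors of $\Pi^t$ gives $a_0-a_1\le C\D_h(\sqrt F)$.
\end{proof}

\subsection{The moving particle lemma}

The next comparison is well known; see \cite{Yau,Qua,BBD}. The proof below adapts the argument in \cite{Qua} to the torus.

\begin{lem}\label{lem:moving}
For every attainable $s$ and every $f$, with $C=C(d,\beta)$,
\[
\frac1n\sum_{i,j}\int(\nabla_{ij}f)^2d\Can_s\le CL^2\sum_{i\sim j}\int(\nabla_{ij}f)^2d\Can_s .
\]
\end{lem}

\begin{proof}
Extend $f$ by zero outside $\{\bar\sigma=s\}$, and work in $L^2(\GC_0)$. It is enough to show that $\|\nabla_{ij}f\|\le C\sum_e\|\nabla_ef\|$, where $e$ runs over the edges of a geodesic from $i$ to $j$. Indeed, we may then apply Cauchy--Schwarz and choose the geodesics in a translation-invariant way, so that each edge is used by at most $dLn$ pairs.

For geodesics of length at most $3$, the claim follows by composing transpositions. Otherwise, choose sites $i=x_0,\ldots,x_r=j$ along the geodesic, at successive distances $2$ or $3$, and condition on all other spins. The chosen spins become independent, with fields $|\alpha_x|\le2d\beta$. For chosen sites $x,z$, let $D(x,z)$ be the $L^2$ norm, over the remaining chosen spins, of
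\[
f|_{\sigma_x=1,\,\sigma_z=-1}-f|_{\sigma_x=-1,\,\sigma_z=1}.
\]
It is comparable to the conditional norm of $\nabla_{xz}f$.

For three chosen sites $x,y,z$, let $f_\epsilon(x)$ be the value of $f$ when $x$ has spin $-\epsilon$ and the other two have spin $\epsilon$. Then $D(x,z)^2=\sum_{\epsilon=\pm1}\P(\sigma_y=\epsilon)\,\E(f_\epsilon(x)-f_\epsilon(z))^2$. The triangle inequality gives
\[
D(x,z)\le e^{|\alpha_y-\alpha_z|}D(x,y)+e^{|\alpha_y-\alpha_x|}D(y,z).
\]
Apply this recursively, always splitting an interval at an interior site of largest field. Along any branch, the fields at the successive left endpoints are non-increasing after the first change, and likewise for the right endpoints. The exponents therefore have a bounded sum, and $D(x_0,x_r)\le C\sum_lD(x_l,x_{l+1})$. Removing the conditioning and using the case of short geodesics proves the claim.
\end{proof}

\begin{thebibliography}{99}
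\small

\bibitem{ABF} M.~Aizenman, D.~J. Barsky and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.

\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BM} F.~Barthe and E.~Milman. Transference principles for log-Sobolev and spectral-gap with applications to conservative spin systems. \emph{Comm. Math. Phys.} 323, 2013. arXiv:1202.5318.

\bibitem{BB} R.~Bauerschmidt and T.~Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} 276, 2019.

\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. Kawasaki dynamics beyond the uniqueness threshold. arXiv:2310.04609.

\bibitem{BD} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77, 2024. arXiv:2202.02295.

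\bibitem{BKL} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.

\bibitem{CCM} N.~Cancrini, F.~Cesi and F.~Martinelli. The spectral gap for the Kawasaki dynamics at low temperature. \emph{J. Stat. Phys.} 95, 1999.

\bibitem{CM} N.~Cancrini and F.~Martinelli. On the spectral gap of Kawasaki dynamics under a mixing condition revisited. \emph{J. Math. Phys.} 41, 2000.

\bibitem{CMR} N.~Cancrini, F.~Martinelli and C.~Roberto. The logarithmic Sobolev constant of Kawasaki dynamics under a mixing condition revisited. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38, 2002.

\bibitem{Cap} P.~Caputo. Uniform Poincar\'e inequalities for unbounded conservative spin systems: the non-interacting case. \emph{Stochastic Process. Appl.} 106, 2003.

\bibitem{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. arXiv:2203.04163.

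\bibitem{Dar} J.~N. Darroch. On the distribution of the number of successes in independent trials. \emph{Ann. Math. Statist.} 35, 1964.

\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.

\bibitem{FV} S.~Friedli and Y.~Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem{GOVW} N.~Grunewald, F.~Otto, C.~Villani and M.~G. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45, 2009.

\bibitem{KPPY} A.~Kuchukova, M.~Pappik, W.~Perkins and C.~Yap. Fast and slow mixing of the Kawasaki dynamics on bounded-degree graphs. In \emph{APPROX/RANDOM}, 2024.

\bibitem{KM} Y.~Kwon and G.~Menz. Uniform LSI for the canonical ensemble on the 1d-lattice with strong, finite-range interaction. arXiv:1807.04333.

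\bibitem{LY} S.~L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156, 1993.

\bibitem{LS} E.~Lubetzky and A.~Sly. Cutoff for the Ising model on the lattice. \emph{Invent. Math.} 191, 2013.

\bibitem{MaOl} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Comm. Math. Phys.} 161, 1994.

\bibitem{Menz} G.~Menz. LSI for Kawasaki dynamics with weak interaction. \emph{Comm. Math. Phys.} 307, 2011.

\bibitem{MO} G.~Menz and F.~Otto. Uniform logarithmic Sobolev inequalities for conservative spin systems with super-quadratic single-site potential. \emph{Ann. Probab.} 41, 2013.

\bibitem{Miclo} L.~Miclo. On hyperboundedness and spectrum of Markov operators. \emph{Invent. Math.} 200, 2015.

\bibitem{Mil} E.~Milman. Isoperimetric and concentration inequalities: equivalence under curvature lower bound. \emph{Duke Math. J.} 154, 2010.

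\bibitem{NN} C.~T. Ng and K.~Nikodem. On approximately convex functions. \emph{Proc. Amer. Math. Soc.} 118, 1993.

\bibitem{Ott} S.~Ott. Weak mixing and analyticity of the pressure in the Ising model. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem{Qua} J.~Quastel. Bulk diffusion in a system with site disorder. \emph{Ann. Probab.} 34, 2006.

\bibitem{Var} S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. II. In \emph{Pitman Res. Notes Math. Ser.} 283, 1993.

\bibitem{Wang} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.

\bibitem{Yau} H.-T. Yau. Logarithmic Sobolev inequality for lattice gases with mixing conditions. \emph{Comm. Math. Phys.} 181, 1996.

\end{thebibliography}
\end{document}
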